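\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rr}{\mathbf{r}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\cd}{cd}

\title[Non-Lewin groups and the Thurston norm]{Locally indicable groups that are not Lewin and inequalities of Thurston norms}
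\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Jaikin-Zapirain that every locally indicable group is a Lewin group. We construct a locally indicable hyperbolic group $G$, with six generators and twelve relators, such that $E[G]$ has no universal division ring of fractions for any division ring $E$. This group is virtually special and has a Lewin subgroup of finite index. In each odd characteristic we also give an abelian-by-free counterexample.

S\'anchez-Peralta confirmed the conjecture for $3$-manifold groups and deduced an inequality of Thurston norms that solves Simon's knot genus problem. We extend that inequality to maps whose image has finite index, under a weaker homological hypothesis. We also show that the vanishing of $L^2$-homology behind it fails for general locally indicable quotients of knot groups.
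\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $E$ be a division ring and let $G$ be a group. The group ring $E[G]$ may embed in many different division rings, and one would like to single out the most generic of them. Following Cohn \cite{Cohn}, a division ring of fractions $\D$ of a ring $R$ is \emph{universal} if no homomorphism from $R$ to a division ring gives a matrix larger rank than it has over $\D$. Jaikin-Zapirain \cite[Proposition 4.1]{JZ} showed that $\Q[G]$ can have a universal division ring of fractions only if $G$ is \emph{locally indicable}, meaning that each non-trivial finitely generated subgroup maps onto $\Z$. For such groups there is a natural candidate, the Hughes-free division ring, which is unique when it exists \cite{Hughes}. A locally indicable group $G$ is a \emph{Lewin group} if, for every crossed product $E*G$, this division ring exists and is universal.

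\begin{conj}[{\cite[Conjecture 1]{JZ}}]\label{conj:Lewin}
Every locally indicable group is a Lewin group.
\end{conj}

Jaikin-Zapirain proved the conjecture for amenable groups, for residually torsion-free nilpotent groups and for free-by-cyclic groups. He also showed that an extension of a Lewin group with locally indicable amenable quotient is Lewin \cite[Theorems 1.1 and 3.7]{JZ}. S\'anchez-Peralta \cite[Theorem 1.5]{SP} proved the conjecture for $3$-manifold groups, and this was the main step in his solution of Simon's knot genus problem. Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta \cite[Theorem 1.6]{JKS} then treated all torsion-free virtually free-by-cyclic groups. The existence half of the conjecture holds for group algebras over fields of characteristic zero \cite{JL}; see \cite{FSP,FGS} for progress over other coefficients.

The universality half predicts that a square matrix over $\Q[G]$ with invertible augmentation is invertible over the Hughes-free division ring. Howie and Schneebeli \cite{HS} proved the weaker statement that such a matrix has no kernel over $\Q[G]$ itself. In this paper we show that the prediction is false.

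Let $F$ be the free group on $s$ and $t$, and put
\[
S=\{s,s^{-1},t,t^{-1}\},\qquad \PP=\{(x,y)\in S\times S : xy\neq 1\}.
\]
The set $\PP$ has twelve elements. Call a word $r(a,b)$ \emph{suitable} if it is cyclically reduced, is not the word $a$, and has exponent sum $1$ in $a$ and $0$ in $b$. An example is $a^2ba^{-1}b^{-1}$. For a family $\rr=(r_{x,y})_{(x,y)\in\PP}$ of suitable words, define
\[
G_{\rr}=\bigl\langle\, s,\ t,\ a_x\ (x\in S) \ \bigm|\ r_{x,y}(a_x,\ y a_y y^{-1})=1 \ \text{ for } (x,y)\in\PP \,\bigr\rangle .
\]

\begin{thm}\label{thm:main}
Let $\rr$ be a family of suitable words and let $G=G_{\rr}$. Then $G$ is locally indicable, and there is a matrix $A\in\Mat_{12}(\Z[G])$ such that
\begin{enumerate}[label=(\roman*)]
\item the augmentation of $A$ is the identity matrix, and
\item $A$ is singular over every division ring whose multiplicative group contains $G$.
\end{enumerate}
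Consequently, for every division ring $E$ the ring $E[G]$ has no universal division ring of fractions. In particular, Conjecture~\ref{conj:Lewin} is false.
\end{thm}

The freedom in the choice of $\rr$ allows us to find counterexamples that share the main structural properties of hyperbolic knot groups.

\begin{cor}\label{cor:hyperbolic}
There is a locally indicable hyperbolic group $G$ of cohomological dimension $2$ which is virtually compact special and has a Lewin subgroup of finite index, but is not Lewin. For every division ring $E$, the Hughes-free division ring of $E[G]$ exists and is not universal.
\end{cor}

The results of \cite{SP,JKS} pass from a Lewin subgroup of finite index to the whole group by homological arguments. Corollary~\ref{cor:hyperbolic} shows that no general principle allows this step. In positive characteristic the conjecture already fails for an extension of an abelian group by a free group. Hence amenability of the quotient cannot be dropped from the extension theorem in \cite{JZ}.

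\begin{thm}\label{thm:affine}
For every odd prime $p$ there is a semidirect product $G_p=\Z[1/p]^2\rtimes F$ such that $E[G_p]$ has no universal division ring of fractions whenever $E$ is a division ring of characteristic $p$.
\end{thm}

Let us explain the idea behind Theorem~\ref{thm:main}. A suitable relation $r(a,b)=1$ makes $a$ small compared with $b$, in the sense that every homomorphism $\langle a,b\rangle\to\Z$ kills $a$. Imposing such relations along a directed cycle gives a perfect group, as in Higman's construction \cite{Higman}. We impose them instead along the non-backtracking paths of the Cayley tree of $F$. There are no cycles, and the resulting group is locally indicable. In a division ring, however, we may also divide by $1-s$ and $1-t$, and then the relations do close up: the twelve elements
\[
(a_x-1)\,y\,(1-y)^{-1},\qquad (x,y)\in\PP,
\]
generate a non-zero $\Z[G]$-module with trivial coinvariants. The underlying combinatorics is that of the classical paradoxical decomposition of $F$.

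\subsection{Knots and the Thurston norm}

A $3$-manifold is \emph{admissible} if it is compact, connected, orientable and irreducible, has empty or toroidal boundary, and has infinite fundamental group. We write $x_M$ for the Thurston norm on $H^1(M;\R)$ \cite{Thurston}. Settling a conjecture of Friedl and L\"uck \cite{FL}, S\'anchez-Peralta \cite[Theorem 1.2]{SP} proved that $x_M(f^*\phi)\geq x_N(\phi)$ for every map $f\colon M\to N$ of admissible $3$-manifolds that is surjective on fundamental groups and bijective on all rational homology groups. We weaken both hypotheses.

\begin{thm}\label{thm:thurston}
Let $f\colon M\to N$ be a map between admissible $3$-manifolds such that $f_*\pi_1(M)$ has finite index $d$ in $G=\pi_1(N)$. Assume one of the following.
\begin{enumerate}[label=(\roman*)]
\item The map $f$ is injective on $H_1(-;\Q)$ and surjective on $H_2(-;\Q)$.
\item There is a homomorphism from $\Q[G]$ to a division ring $\E$ such that $H_1(M;\E)=0$.
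\end{enumerate}
Then $x_M(f^*\phi)\geq d\cdot x_N(\phi)$ for every $\phi\in H^1(N;\R)$.
\end{thm}

The constant $d$ is attained by covering maps. Taking $\E$ to be a field of rational functions in one variable, we see that (ii) holds as soon as a single non-zero class $\psi\in H^1(N;\Z)$ pulls back to a class with non-zero Alexander polynomial. This is so, for instance, when $f^*\psi$ is fibered or $b_1(M)=1$. The proof follows \cite{FL,SP} and rests on the Lewin property established in \cite{SP}; the additional observation is that universality can be used with any division ring and with relative chain complexes. We obtain a version of Simon's problem for links. Here $X_{\LL}$ denotes the exterior of a link $\LL$ in $S^3$.

\begin{cor}\label{cor:links}
Let $\LL$ and $\LL'$ be non-split links with the same number of components, and suppose that the multivariable Alexander polynomial of $\LL$ is non-zero. If $f\colon\pi_1(X_{\LL})\to\pi_1(X_{\LL'})$ is an epimorphism, then $x_{X_{\LL}}(f^*\phi)\geq x_{X_{\LL'}}(\phi)$ for every $\phi\in H^1(X_{\LL'};\R)$.
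\end{cor}

The condition on the Alexander polynomial cannot be omitted (Remark~\ref{rem:sharp}).

All these inequalities come from the vanishing of the first $L^2$-Betti number of a regular cover. For a knot exterior, this number vanishes whenever the deck group is poly-(torsion-free abelian) \cite{COT}, and more generally whenever it is Lewin. Conjecture~\ref{conj:Lewin} would have given the same for every locally indicable deck group. Theorem~\ref{thm:main} shows that there is not even a bound.

\begin{cor}\label{cor:knots}
There is a finitely presented locally indicable group $\Gamma$ with the following property. For every $m\geq1$ there are a knot $K\subset S^3$ and an epimorphism $\pi_1(X_K)\to\Gamma$ such that the associated $\Gamma$-cover of $X_K$ has first $L^2$-Betti number at least $m$.
\end{cor}

\subsection*{Organization of the paper}
Section~\ref{sec:prelims} collects the results that we quote. In Section~\ref{sec:nonLewin} we prove Theorem~\ref{thm:main}, Corollary~\ref{cor:hyperbolic} and Theorem~\ref{thm:affine}. Section~\ref{sec:thurston} contains the results on $3$-manifolds and ends with the questions that we leave open.

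\section{Preliminaries}\label{sec:prelims}

All rings have a unit, which homomorphisms preserve. The augmentation map of a group ring is denoted by $\varepsilon$ and is applied to matrices entrywise.

\subsection{Division ring embeddings}

A \emph{division $R$-ring} is a division ring $\D$ together with a homomorphism $R\to\D$. We write $\rk_{\D}(A)$ for the rank of the image in $\D$ of a matrix $A$ over $R$. If the homomorphism is injective and its image generates $\D$ as a division ring, then $\D$ is a \emph{division ring of fractions} of $R$. It is \emph{universal} if moreover
\[
\rk_{\D}(A)\geq \rk_{\E}(A)
\]
for every matrix $A$ over $R$ and every division $R$-ring $\E$. The augmentation makes $E$ a division $E[G]$-ring. So a universal division ring of fractions of $E[G]$ must invert every square matrix whose augmentation is invertible.

Let $G$ be locally indicable. A division ring of fractions of $E*G$ is \emph{Hughes-free} if, whenever $H=U\rtimes\langle h\rangle$ is a finitely generated subgroup of $G$ with $h\neq1$, the powers of $h$ are linearly independent over the division subring generated by $E*U$. Our counterexamples make no use of this condition.

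\begin{lem}\label{lem:complex}
Let $\D$ be a universal division ring of fractions of $R$, let $\E$ be a division $R$-ring, and let $C_*$ be a complex of finitely generated free $R$-modules. Then for every $n$
\[
\dim_{\D}H_n(\D\otimes_R C_*)\leq\dim_{\E}H_n(\E\otimes_R C_*).
\]
\end{lem}

\begin{proof}
If $C_n=R^k$, the left side is $k-\rk_{\D}(\partial_n)-\rk_{\D}(\partial_{n+1})$. The right side is given by the same formula with $\E$ in place of $\D$.
\end{proof}

\subsection{\texorpdfstring{$L^2$}{L2}-Betti numbers and the Thurston norm}

Let $X$ be a connected CW-complex with a homomorphism $\mu\colon\pi_1(X)\to G$. For a division $\Q[G]$-ring $\E$, we write $H_*(X;\E)$ for the homology of $\E\otimes_{\Z[\pi_1(X)]}C_*(\widetilde X)$, and similarly for pairs and for groups.

Suppose that $G$ is countable and locally indicable. By \cite{JL}, the division closure $\D_G$ of $\Q[G]$ in the algebra of operators affiliated to $G$ is the Hughes-free division ring of $\Q[G]$. We have $\D_H\subseteq\D_G$ for $H\leq G$. If $\mu$ is onto, then $\dim_{\D_G}H_n(X;\D_G)$ is the $n$th $L^2$-Betti number of the $G$-cover of $X$.

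We need the following facts about $3$-manifolds. Part (i) is due to Lott and L\"uck \cite{LL}. Parts (ii) and (iii) are \cite[Theorems 0.2, 4.1 and 5.5]{FL}, in the form given in \cite[Section 4 and Theorem 4.3]{SP}. Part (iv) is \cite[Corollary 6.13]{Gabai} and part (v) is \cite[Corollary 3.9]{SP}.

\begin{thm}\label{thm:3mfld}
Let $M$ be an admissible $3$-manifold with fundamental group $H$.
\begin{enumerate}[label=(\roman*)]
\item $b_1^{(2)}(H)=0$.
\item If $\psi\colon H\to\Z$ is onto, then $x_M(\psi)=b_1^{(2)}(\ker\psi)$.
\item Let $\mu\colon H\to G$ and $\phi\colon G\to\Z$ be epimorphisms, where $G$ is locally indicable and $U=\ker\phi$ is non-trivial. Put $\psi=\phi\circ\mu$. If $H_1(M;\D_G)=0$, then
\[
\dim_{\D_U}H_1(\ker\psi;\D_U)\leq b_1^{(2)}(\ker\psi).
\]
\item If $\pi\colon\widehat M\to M$ is a connected cover of finite degree $d$, then $x_{\widehat M}(\pi^*\phi)=d\cdot x_M(\phi)$ for all $\phi\in H^1(M;\R)$.
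\item If $b_1(M)>0$, then $H$ is a Lewin group.
\end{enumerate}
\end{thm}

\subsection{Locally indicable groups}

Locally indicable groups are torsion-free. The class is closed under subgroups and extensions, and by the Kurosh subgroup theorem under free products. We use two further standard closure properties.

\begin{lem}\label{lem:closure}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $G=G_1*_CG_2$, where $G_1$ and $G_2$ are locally indicable and $C$ is a retract of $G_2$. Then $G$ is locally indicable.
\item A direct limit of locally indicable groups, along homomorphisms that need not be injective, is locally indicable.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The retraction $G_2\to C$ extends to a retraction $G\to G_1$. Its kernel meets the conjugates of $G_1$ trivially, so it acts on the Bass--Serre tree with trivial edge stabilizers. It is therefore a free product of a free group and subgroups of conjugates of $G_2$, and hence locally indicable. Thus so is $G$.

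(ii) Suppose that elements $h_1,\dots,h_n$ of the limit generate a group with finite abelianization. Then there are $m\geq1$ and words $w_i$ in the commutator subgroup of a free group such that $h_i^m=w_i(h_1,\dots,h_n)$ for all $i$. These finitely many equations hold for some lifts of the $h_i$ to one group of the system. The lifts generate a subgroup with finite abelianization, so they are trivial. Hence so are the $h_i$.
\end{proof}

\begin{thm}[Brodski\u{\i} \cite{Brodskii}, Howie \cite{Howie}]\label{thm:Howie}
Let $G_1$ and $G_2$ be locally indicable, and let $r\in G_1*G_2$ be a cyclically reduced element of length at least $2$ that is not a proper power. Then the quotient of $G_1*G_2$ by the normal closure of $r$ is locally indicable, and $G_1$ and $G_2$ embed in it.
\end{thm}

\section{Locally indicable groups need not be Lewin}\label{sec:nonLewin}

We first give a criterion that produces the singular matrix, and then verify it for the groups $G_{\rr}$ and $G_p$.

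\subsection{A singular matrix with identity augmentation}

\begin{prop}\label{prop:matrix}
Let $k$ be a commutative ring, let $G$ be a group containing $F$, and let $c_x\in k[G]$ for $x\in S$. Suppose that for each $(x,y)\in\PP$ there are $\delta_{x,y},\eta_{x,y},\theta_{x,y}\in k[G]$, with augmentations $1$, $0$, $0$ respectively, such that
\begin{equation}\label{eq:relation}
\delta_{x,y}\,c_x+\eta_{x,y}\,y\,c_y\,y^{-1}+\theta_{x,y}\,c_{y^{-1}}=0.
\end{equation}
Then there is a matrix $A\in\Mat_{12}(k[G])$ with $\varepsilon(A)=I$ that is singular over every division $k[G]$-ring in which $1-s$, $1-t$ and at least one $c_x$ are non-zero.
\end{prop}

\begin{proof}
For $y\in S$, let $\bar y=t$ if $y=s^{\pm1}$ and $\bar y=s$ if $y=t^{\pm1}$. The pairs $(y,y)$, $(y,\bar y)$ and $(y,\bar y^{-1})$ all belong to $\PP$. Let $e_{x,y}$, for $(x,y)\in\PP$, be the standard row vectors of length $12$, and put
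\[
e'_y=e_{y,y}-e_{y,\bar y}-e_{y,\bar y^{-1}} .
\]
Define $A$ to be the matrix whose row indexed by $(x,y)$ is
\[
\delta_{x,y}\,e_{x,y}+\eta_{x,y}\,y\,e'_y-\theta_{x,y}\,e'_{y^{-1}} .
\]
The assumption on the augmentations gives $\varepsilon(A)=I$.

Let $\D$ be a division ring as in the statement. In $\D$ the element $q_y=y(1-y)^{-1}$ is defined and non-zero for every $y\in S$. We have $y^{-1}q_y=(1-y)^{-1}=1+q_y$ and $q_{y^{-1}}=(y-1)^{-1}$. Thus
\begin{equation}\label{eq:q}
y^{-1}q_y=1+q_y\qquad\text{and}\qquad q_y+q_{y^{-1}}=-1 .
\end{equation}
Let $u\in\D^{12}$ be the column vector with entries $u_{x,y}=c_xq_y$. It is non-zero, since some $c_x$ is non-zero. Applying the second identity of \eqref{eq:q} to $\bar y$ gives
\[
e'_y\,u=c_y\,(q_y-q_{\bar y}-q_{\bar y^{-1}})=c_y\,(1+q_y).
\]
By \eqref{eq:q} again, it follows that
\[
e'_y\,u=c_y\,y^{-1}q_y\qquad\text{and}\qquad e'_{y^{-1}}\,u=c_{y^{-1}}(1+q_{y^{-1}})=-c_{y^{-1}}\,q_y .
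\]
Therefore the entry of $Au$ indexed by $(x,y)$ is
\[
\bigl(\delta_{x,y}\,c_x+\eta_{x,y}\,y\,c_y\,y^{-1}+\theta_{x,y}\,c_{y^{-1}}\bigr)\,q_y ,
\]
which is zero by \eqref{eq:relation}. So $Au=0$, and $A$ is singular over $\D$.
\end{proof}

\subsection{The groups \texorpdfstring{$G_{\rr}$}{Gr}}

Throughout this subsection $\rr$ is a family of suitable words and $G=G_{\rr}$. Every suitable word satisfies $r(1,b)=1$, because its exponent sum in $b$ is zero. Killing the generators $a_x$ therefore defines a retraction of $G$ onto $F$. Let $W$ be its kernel, so that $G=W\rtimes F$.

Identify $(g,x)\in F\times S$ with the oriented edge from $gx^{-1}$ to $g$ in the Cayley tree of $F$. For $(x,y)\in\PP$, call $e'=(gy,y)$ a \emph{successor} of $e=(g,x)$, write $e\to e'$, and put $r_{e,e'}=r_{x,y}$. Thus $e\to e'$ means that $e$ followed by $e'$ is a path without backtracking. With $a_{(g,x)}=ga_xg^{-1}$, the Reidemeister--Schreier presentation of $W$ is
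\begin{equation}\label{eq:W}
W=\bigl\langle\, a_e\ (e\in F\times S)\ \bigm|\ r_{e,e'}(a_e,a_{e'})=1\ \text{ whenever } e\to e'\,\bigr\rangle .
\end{equation}
We shall build $W$ one generator at a time from the following groups.

\begin{lem}\label{lem:block}
Let $n\geq0$, let $r_1,\dots,r_n$ be suitable words, and let
\[
B=\langle\, a,b_1,\dots,b_n\mid r_1(a,b_1),\dots,r_n(a,b_n)\,\rangle .
\]
Then $B$ is locally indicable, $a\neq1$ in $B$, and $b_1,\dots,b_n$ freely generate a retract of $B$.
\end{lem}

\begin{proof}
Killing $a$ maps $B$ onto the free group on $b_1,\dots,b_n$, which gives the last assertion. We prove the other two by induction on $n$, the case $n=0$ being clear.

Let $B'$ be the group defined by $r_1,\dots,r_{n-1}$. By induction it is locally indicable and $a$ has infinite order in it. A suitable word involves both letters. Hence, after a cyclic permutation, $r_n(a,b_n)$ is a cyclically reduced element of $B'*\langle b_n\rangle$ of length at least $2$. Any root of it is an initial segment of its normal form, and so lies in $\langle a\rangle*\langle b_n\rangle$. As the exponent sum of $a$ is $1$, there is no proper root. By Theorem~\ref{thm:Howie}, $B$ is locally indicable and contains $B'$.
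\end{proof}

\begin{prop}\label{prop:li}
The group $G$ is locally indicable, and $a_x\neq1$ in $G$ for every $x\in S$.
\end{prop}

\begin{proof}
For a finite set $\Omega$ of oriented edges, let $W_\Omega$ be the group with generators $a_e$, $e\in\Omega$, and those relations of \eqref{eq:W} for which $e,e'\in\Omega$. We show by induction on $|\Omega|$ that $W_\Omega$ is locally indicable and that all its generators $a_e$ are non-trivial. The empty set presents the trivial group, so let $\Omega$ be non-empty.

A tree has no closed path without backtracking. Hence some $e\in\Omega$ is not the successor of any element of $\Omega$. Put $\Omega'=\Omega\smallsetminus\{e\}$ and let $e_1,\dots,e_n$ be the successors of $e$ in $\Omega$, where $0\leq n\leq3$. Then $W_\Omega$ is obtained from $W_{\Omega'}$ by adding the generator $a_e$ and the $n$ relations $r_{e,e_i}(a_e,a_{e_i})=1$.

We claim that $a_{e_1},\dots,a_{e_n}$ freely generate a free subgroup $C$ of $W_{\Omega'}$. Let $\Omega_i$ consist of $e_i$ and all the edges that can be reached from it by a chain of successors inside $\Omega'$. The sets $\Omega_i$ lie in different branches of the tree at the terminal vertex of $e$, so they are pairwise disjoint. Killing the generators outside $\Omega_1\cup\dots\cup\Omega_n$ defines a homomorphism
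\[
W_{\Omega'}\longrightarrow W_{\Omega_1}*\dots*W_{\Omega_n}.
\]
To see this, consider the relation attached to a pair $f\to f'$ in $\Omega'$. If $f\in\Omega_i$, then $f'\in\Omega_i$ and the relation holds in $W_{\Omega_i}$. If $f$ lies in no $\Omega_i$, then $a_f$ is killed and the relation holds because $r_{f,f'}(1,b)=1$. By induction $a_{e_i}$ has infinite order in $W_{\Omega_i}$. The images of $a_{e_1},\dots,a_{e_n}$ are therefore a free basis of the subgroup they generate, which proves the claim.

Let $B$ be the group of Lemma~\ref{lem:block} for the words $r_{e,e_1},\dots,r_{e,e_n}$. Identifying $a$ with $a_e$ and $b_i$ with $a_{e_i}$, we obtain
\[
W_\Omega=W_{\Omega'}*_CB ,
\]
where $C$ is a retract of $B$. By Lemma~\ref{lem:closure}(i), $W_\Omega$ is locally indicable. Both factors embed in it, so all its generators are non-trivial. This completes the induction.

The group $W$ is the direct limit of the groups $W_\Omega$. Hence every $a_e$ is non-trivial in $W$, and $W$ is locally indicable by Lemma~\ref{lem:closure}(ii). So is $G=W\rtimes F$.
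\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Local indicability is Proposition~\ref{prop:li}. For any word $r(a,b)$, the fundamental formula of Fox calculus \cite{Fox} reads
\[
r-1=\frac{\partial r}{\partial a}\,(a-1)+\frac{\partial r}{\partial b}\,(b-1),
\]
and the augmentations of the two derivatives are the exponent sums of $a$ and $b$ in $r$. Take $r=r_{x,y}$ and substitute $a=a_x$ and $b=ya_yy^{-1}$. Writing $\delta_{x,y}$ and $\eta_{x,y}$ for the images of the derivatives in $\Z[G]$, we get
\[
\delta_{x,y}\,(a_x-1)+\eta_{x,y}\,y\,(a_y-1)\,y^{-1}=0,\qquad \varepsilon(\delta_{x,y})=1,\quad\varepsilon(\eta_{x,y})=0 .
\]
This is \eqref{eq:relation} with $k=\Z$, $c_x=a_x-1$ and $\theta_{x,y}=0$. The elements $s$, $t$ and $a_x$ are non-trivial in $G$, so the matrix $A$ of Proposition~\ref{prop:matrix} satisfies (i) and (ii).

Finally, let $E$ be a division ring and let $\D$ be any division ring of fractions of $E[G]$. The image of $A$ in $\Mat_{12}(E[G])$ has rank $12$ over $E$, through the augmentation, and rank at most $11$ over $\D$. Hence $\D$ is not universal.
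\end{proof}

\subsection{A hyperbolic example}

\begin{proof}[Proof of Corollary~\ref{cor:hyperbolic}]
For $m\geq1$ put
\[
w_m=b^{m}\,a^{-1}\,b^{-m-1}\,a\,b^{-m-2}\,a^{-1}\,b^{m+3}\,a ,
\]
a word in which both exponent sums are zero. Number the elements of $\PP$ by $j=0,\dots,11$, and assign to the $j$th the suitable word
\[
w_m\,w_{m+4}\,w_{m+8}\,w_{m+12}\,w_{m+16}\;a,\qquad m=1000+20j .
\]
Let $G=G_{\rr}$ for this family. Each relator of $G$ is a cyclically reduced word consisting of twenty \emph{blocks} $y\,a_y^{\,l}\,y^{-1}$, separated by powers of $a_x$ of length at most $2$. Over all twelve relators, the numbers $|l|$ run through $1000,\dots,1239$, each occurring once.

A given block therefore occurs at only one place in the cyclic words given by the relators and their inverses, so no piece contains a whole block. It follows that every piece has length at most $2\cdot1240+2=2482$. Every relator has length greater than $20000$, so the presentation satisfies the condition $C'(1/6)$. No relator is a proper power, as each has exponent sum $1$ in some $a_x$. Thus $G$ is hyperbolic and its presentation complex is aspherical. Since $\chi(G)=1-6+12=7$, the group is not free and $\cd(G)=2$.

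By Wise \cite{Wise}, $G$ acts properly and cocompactly on a CAT(0) cube complex, and by Agol \cite{Agol} it is virtually compact special. So a subgroup of finite index embeds in a right-angled Artin group \cite{HW}. This subgroup is residually torsion-free nilpotent \cite{DK}, and hence Lewin \cite[Theorem 1.1]{JZ}. Group rings over division rings of locally indicable virtually compact special groups have Hughes-free division rings \cite{FSP}. The remaining assertions follow from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Abelian-by-free examples}

In characteristic $p$ the identity $v^p-1=(v-1)^p$ can play the role of the suitable relations.

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Write $V=\Z[1/p]^2$ multiplicatively, and consider the elements
\[
v_s=(1,0),\qquad v_{s^{-1}}=(0,1),\qquad v_t=(1,1),\qquad v_{t^{-1}}=(1,2).
\]
For each $y\in S$ the pair $v_y,v_{y^{-1}}$ is a basis of $\Z^2$. Since $p$ is odd, any two of the four vectors are linearly independent modulo $p$. Let $G_p=V\rtimes F$, where
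\[
y\,v_y\,y^{-1}=v_y^{\,p},\qquad y\,v_{y^{-1}}\,y^{-1}=v_{y^{-1}}^{1/p}\qquad (y\in S).
\]
This group is locally indicable, being an extension of $V$ by $F$. For $x\in S$ put
\[
c_x=\prod_{z\in S\smallsetminus\{x\}}(v_z-1)\ \in\ \FF_p[V].
\]
These elements are non-zero. We check that they satisfy \eqref{eq:relation}.

Fix $y\in S$. Let $R$ be the group algebra over $\FF_p$ of the free abelian group with basis $v_y$ and $v_{y^{-1}}^{1/p}$. Its augmentation ideal $\mm$ is generated by $X=v_y-1$ and $Y=v_{y^{-1}}^{1/p}-1$. For $z\in S$, write $v_z=v_y^{\,i}\,v_{y^{-1}}^{\,j}$ with $i,j\in\Z$. Modulo $\mm^2$ we have
\begin{align*}
v_z-1&=(1+X)^i(1+Y^p)^j-1\equiv iX,\\
y\,v_z\,y^{-1}-1&=(1+X^p)^i(1+Y)^j-1\equiv jY.
\end{align*}
Here $p\nmid i$ if $z\neq y^{-1}$, and $p\nmid j$ if $z\neq y$. So there are $\lambda,\lambda'\in\FF_p^{\times}$ with
\[
c_{y^{-1}}\equiv\lambda X^3\qquad\text{and}\qquad y\,c_y\,y^{-1}\equiv\lambda'Y^3\pmod{\mm^4}.
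\]
Let $J$ be the ideal of $R$ generated by $c_{y^{-1}}$ and $y\,c_y\,y^{-1}$. Every monomial of degree $5$ in $X$ and $Y$ is divisible by $X^3$ or by $Y^3$, so $\mm^5=\mm^2J+\mm^6$. By Nakayama's lemma there is $\delta\in1+\mm$ with $\delta\,\mm^5\subseteq\mm^2J$.

If $(x,y)\in\PP$, then $x\neq y^{-1}$, so $v_{y^{-1}}-1=Y^p$ is one of the three factors of $c_x$. Hence $c_x\in\mm^{p+2}\subseteq\mm^5$, and $\delta c_x\in\mm^2J$. This is a relation of the form \eqref{eq:relation}.

Proposition~\ref{prop:matrix} now gives a matrix over $\FF_p[G_p]$ with identity augmentation that is singular over every division ring containing $\FF_p[G_p]$. If $E$ has characteristic $p$, then $E[G_p]$ contains $\FF_p[G_p]$, so no division ring of fractions of $E[G_p]$ is universal.
\end{proof}

\section{Inequalities of Thurston norms}\label{sec:thurston}

We now return to $3$-manifold groups, where universality does hold.

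\begin{proof}[Proof of Theorem~\ref{thm:thurston}]
There is nothing to prove if $b_1(N)=0$. Otherwise $G$ is Lewin by Theorem~\ref{thm:3mfld}(v), so $\D_G$ is universal. We first show that
\begin{equation}\label{eq:vanishing}
H_1(M;\D_G)=0 .
\end{equation}
Under assumption (ii), this is Lemma~\ref{lem:complex} applied to $\Q[G]\otimes_{\Z[\pi_1(M)]}C_*(\widetilde M)$. Under assumption (i), make $f$ cellular and replace $N$ by the mapping cylinder. The long exact sequence of the pair gives $H_2(N,M;\Q)=0$. The relative chain complex with coefficients in $\Q[G]$ consists of finitely generated free modules, so $H_2(N,M;\D_G)=0$ by Lemma~\ref{lem:complex}. Moreover $H_1(N;\D_G)=0$ by Theorem~\ref{thm:3mfld}(i). Now \eqref{eq:vanishing} follows from the exact sequence
\[
H_2(N,M;\D_G)\to H_1(M;\D_G)\to H_1(N;\D_G).
\]

Let $\widehat G=f_*\pi_1(M)$, let $\pi\colon\widehat N\to N$ be the corresponding cover of degree $d$, and let $\hat f\colon M\to\widehat N$ be the lift of $f$. The manifold $\widehat N$ is admissible and $\hat f$ is surjective on fundamental groups. Since
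\[
H_1(M;\D_G)\cong\D_G\otimes_{\D_{\widehat G}}H_1(M;\D_{\widehat G}),
\]
we also have $H_1(M;\D_{\widehat G})=0$.

From here we argue as in \cite{FL,SP}. Let $\chi\colon\widehat G\to\Z$ be an epimorphism with kernel $U$, and put $\psi=\hat f^*\chi$. If $U$ is trivial, then $x_{\widehat N}(\chi)=0$ by Theorem~\ref{thm:3mfld}(ii). Suppose that it is not. As $\ker\psi$ maps onto $U$, the map $H_1(\ker\psi;\D_U)\to H_1(U;\D_U)$ is onto. Parts (ii) and (iii) of Theorem~\ref{thm:3mfld} then give
\[
x_{\widehat N}(\chi)=b_1^{(2)}(U)\leq\dim_{\D_U}H_1(\ker\psi;\D_U)\leq b_1^{(2)}(\ker\psi)=x_M(\psi).
\]
By homogeneity and continuity, $x_{\widehat N}(\chi)\leq x_M(\hat f^*\chi)$ for all $\chi\in H^1(\widehat N;\R)$. Take $\chi=\pi^*\phi$ and apply Theorem~\ref{thm:3mfld}(iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
Exteriors of non-split links are admissible and aspherical, so $f$ is induced by a map $X_{\LL}\to X_{\LL'}$. Both first homology groups are $\Z^n$, where $n$ is the number of components, so $f$ induces an isomorphism between them. Let $\E$ be the field of fractions of $\Q[H_1(X_{\LL'})]$. The Alexander polynomial of $\LL$ is non-zero precisely when $H_1(X_{\LL};\E)=0$. Thus condition (ii) of Theorem~\ref{thm:thurston} holds.
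\end{proof}

\begin{rem}\label{rem:sharp}
Let $\LL$ be a non-split boundary link with two components. Its group maps onto a free group of rank $2$, with a pair of meridians going to a basis. The group of the $(2,2n)$-torus link $\LL_n$ is generated by two meridians, so we obtain epimorphisms $\pi_1(X_{\LL})\to\pi_1(X_{\LL_n})$ that are isomorphisms on $H_1$. Orient $\LL_n$ as a closed braid. The class taking the value $1$ on both meridians is then fibered with Thurston norm $2n-2$, while its pullback to $X_{\LL}$ does not depend on $n$. So the inequality fails for large $n$. Hence neither the condition on the Alexander polynomial in Corollary~\ref{cor:links} nor the condition on $H_2$ in Theorem~\ref{thm:thurston}(i) can be omitted.
\end{rem}

To prove Corollary~\ref{cor:knots} we use a theorem of Gonz\'alez-Acu\~na \cite{GA} and Johnson \cite{Johnson}: a finitely generated group that is the normal closure of one element is a quotient of the group of a knot in $S^3$.

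\begin{proof}[Proof of Corollary~\ref{cor:knots}]
Let $G=G_{\rr}$ for any family of suitable words. Let $Q$ be the trefoil group, identify its commutator subgroup with $F$, and put
\[
\Gamma=Q*_FG .
\]
This group is finitely presented. The group $Q$ is free-by-cyclic and $F$ is a retract of $G$, so $\Gamma$ is locally indicable by Lemma~\ref{lem:closure}(i). Killing a meridian $\gamma\in Q$ kills $Q$, and hence $s$ and $t$. The relator indexed by $(x,x)$ then becomes $r_{x,x}(a_x,a_x)=a_x$. So $\Gamma$ is the normal closure of $\gamma$.

Let $A$ be the matrix of Theorem~\ref{thm:main} and consider the left module
\[
L=\Z[\Gamma]^{12}/\Z[\Gamma]^{12}A .
\]
Since $\varepsilon(A)=I$, the coinvariants of $L$ vanish. Since $A$ is singular over $\D_\Gamma$, we have $\D_\Gamma\otimes_{\Z[\Gamma]}L\neq0$.

Let $\Lambda=L^m\rtimes\Gamma$, a finitely generated group. The normal closure of $\gamma$ in $\Lambda$ contains $\Gamma$ and therefore also $[\Gamma,L^m]=L^m$, so it is all of $\Lambda$. Hence there are a knot $K$ and an epimorphism $\pi_1(X_K)\to\Lambda$, which we compose with the projection to $\Gamma$. The induced map
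\[
H_1(X_K;\D_\Gamma)\to H_1(\Lambda;\D_\Gamma)
\]
is onto. In the five-term exact sequence
\[
H_2(\Lambda;\D_\Gamma)\to H_2(\Gamma;\D_\Gamma)\to\D_\Gamma\otimes_{\Z[\Gamma]}L^m\to H_1(\Lambda;\D_\Gamma)\to H_1(\Gamma;\D_\Gamma),
\]
the first map is onto because the extension splits. Thus $\D_\Gamma\otimes_{\Z[\Gamma]}L^m$ embeds in $H_1(\Lambda;\D_\Gamma)$, and we conclude that $\dim_{\D_\Gamma}H_1(X_K;\D_\Gamma)\geq m$.
\end{proof}

Our examples refute the universality half of Conjecture~\ref{conj:Lewin} and leave its existence half open. We also do not know whether the following weaker forms of universality hold. Note that the group of Corollary~\ref{cor:hyperbolic} has $b_2^{(2)}\geq7$, and that Corollary~\ref{cor:knots} concerns covers that need not be universal covers. Finite generation is needed in the last question, by \cite{FisherLodha}.

\begin{q}
Let $G$ be a non-trivial locally indicable group.
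\begin{enumerate}[label=(\roman*)]
\item Is $G$ Lewin if it is bi-orderable?
\item Is $\D_G$ universal if $\cd(G)\leq2$ and $b_2^{(2)}(G)=0$?
\item If $G$ is finitely generated, is $b_1^{(2)}(G)\leq b_1(G)-1$?
\end{enumerate}
\end{q}

\begin{thebibliography}{COT03}

\bibitem[Ago13]{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[Bro84]{Brodskii} S. D. Brodski\u{\i}, \emph{Equations over groups, and groups with one defining relation}, Siberian Math. J. \textbf{25} (1984), 235--251.

\bibitem[COT03]{COT} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. (2) \textbf{157} (2003), 433--519.

\bibitem[Coh06]{Cohn} P. M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

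\bibitem[DK92]{DK} G. Duchamp and D. Krob, \emph{The lower central series of the free partially commutative group}, Semigroup Forum \textbf{45} (1992), 385--394.

\bibitem[FGS26]{FGS} S. P. Fisher, G. Gardam and P. S\'anchez-Peralta, \emph{Stable finiteness and combination theorems for Hughes-free embeddings}, arXiv:2611.34571.

\bibitem[FiL26]{FisherLodha} S. P. Fisher and Y. Lodha, \emph{A note on normal generation and the first $\ell^2$-Betti number}, arXiv:2608.25988.

\bibitem[FS26]{FSP} S. P. Fisher and P. S\'anchez-Peralta, \emph{Division rings for group algebras of virtually compact special groups and $3$-manifold groups}, J. Comb. Algebra \textbf{10} (2026), 153--193.

\bibitem[Fox53]{Fox} R. H. Fox, \emph{Free differential calculus. I}, Ann. of Math. (2) \textbf{57} (1953), 547--560.

\bibitem[FL19]{FL} S. Friedl and W. L\"uck, \emph{$L^2$-Euler characteristics and the Thurston norm}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 857--900.

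\bibitem[Gab83]{Gabai} D. Gabai, \emph{Foliations and the topology of $3$-manifolds}, J. Differential Geom. \textbf{18} (1983), 445--503.

\bibitem[GA75]{GA} F. Gonz\'alez-Acu\~na, \emph{Homomorphs of knot groups}, Ann. of Math. (2) \textbf{102} (1975), 373--377.

\bibitem[HW08]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[Hig51]{Higman} G. Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem[How82]{Howie} J. Howie, \emph{On locally indicable groups}, Math. Z. \textbf{180} (1982), 445--461.

\bibitem[HS83]{HS} J. Howie and H. R. Schneebeli, \emph{Homological and topological properties of locally indicable groups}, Manuscripta Math. \textbf{44} (1983), 71--93.

\bibitem[Hug70]{Hughes} I. Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. \textbf{23} (1970), 181--188.

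\bibitem[JZ21]{JZ} A. Jaikin-Zapirain, \emph{The universality of Hughes-free division rings}, Selecta Math. (N.S.) \textbf{27} (2021), Paper No. 74.

\bibitem[JKS26]{JKS} A. Jaikin-Zapirain, M. Kudlinska and P. S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bibitem[JL20]{JL} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020), 1741--1793.

\bibitem[Joh80]{Johnson} D. Johnson, \emph{Homomorphs of knot groups}, Proc. Amer. Math. Soc. \textbf{78} (1980), 135--138.

\bibitem[LL95]{LL} J. Lott and W. L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.

\bibitem[SP26]{SP} P. S\'anchez-Peralta, \emph{Simon's knot genus problem and Lewin $3$-manifold groups}, arXiv:2603.26580.

\bibitem[Thu86]{Thurston} W. P. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339, 99--130.

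\bibitem[Wis04]{Wise} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. \textbf{14} (2004), 150--214.

\end{thebibliography}

\end{document}
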